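\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbD}{\mathbb D}
\newcommand{\hC}{\hat{\mathbb C}}
\newcommand{\cE}{\mathcal E}

\title[A Priori Bounds for Herman Rings]{A Priori Bounds for Herman Rings of Arbitrary Rational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

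\begin{document}

\begin{abstract}
Let $f$ be a rational map with an invariant Herman ring of bounded type. We prove that the boundary components of the ring are quasicircles whose dilatation depends only on the degree of $f$ and the bound on the rotation number, and not on the modulus. Consequently, such rings can only degenerate to Herman curves. We also construct Herman curves with any prescribed critical combinatorics for almost every rotation number.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the shape of thin Herman rings. Let $f : \hC \to \hC$ be a rational map of degree $d \geq 2$. A Fatou component $H$ of $f$ is an (invariant) {\it Herman ring} if there is a conformal isomorphism $\chi : \{1 < |z| < R\} \to H$ such that
$$
f \circ \chi(z) = \chi(e^{2\pi i \theta}z)
$$
for some irrational $\theta \in (0,1)$. We call $\chi$ the {\it linearizing map}, $\theta$ the {\it rotation number}, and $(\log R)/2\pi$ the {\it modulus} of $H$. Periodic rings are covered by passing to an iterate of $f$. Write $\theta = [a_1, a_2, \ldots]$ as a continued fraction. We say that $\theta$ is {\it of type bounded by $\tau$} if $a_k \leq \tau$ for all $k$.

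Let $\bbT := \bbR/\bbZ$. A {\it rotation curve} of $f$ is an embedding $\phi : \bbT \to \hC$ such that
$$
f \circ \phi(t) = \phi(t + \theta)
$$
with $\theta$ irrational. We use the same name for the image $\Gamma := \phi(\bbT)$. A rotation curve is a {\it Herman curve} if it lies in the Julia set, and is not a boundary component of a rotation domain (a periodic Siegel disk or Herman ring).

Denote the components of $\hC \setminus \Gamma$ on the left and on the right of $\phi$ by $\Omega^-$ and $\Omega^+$. Near a noncritical point of $\Gamma$, the map $f$ preserves each of these two {\it sides}. A point $c \in \Gamma$ is an {\it outer critical point of multiplicity $m \geq 1$} if exactly $m$ of the local sectors of $f^{-1}(\Omega^-)$ at $c$ lie in $\Omega^+$. {\it Inner critical points} are defined by exchanging the sides. A critical point may be both inner and outer.

We prove three results.

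\begin{thma}[A priori bounds]
For all $d \geq 2$ and $\tau \geq 1$, there exists $K = K(d, \tau)$ with the following property. Let $H$ be an invariant Herman ring of a rational map of degree $d$, with rotation number of type bounded by $\tau$. Then the linearizing map of $H$ extends to a $K$-quasiconformal homeomorphism of $\hC$. In particular, both components of $\partial H$ are $K$-quasicircles.
\end{thma}

Nothing is assumed here about the modulus of $H$ or about the critical orbits. Let $\Rat_d$ denote the space of rational maps of degree $d$, with the topology of uniform convergence.

\begin{thmb}[Degeneration to Herman curves]
Suppose that $f_i \to f$ in $\Rat_d$, and that $f_i$ has an invariant Herman ring $H_i$ with rotation number of type bounded by $\tau$. If the modulus of $H_i$ tends to $0$, then a subsequence of $\overline{H_i}$ converges in the Hausdorff metric to a Herman curve of $f$. This curve is a $K(d,\tau)$-quasicircle, and contains both an inner and an outer critical point.
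\end{thmb}

\begin{thmc}[Realization for almost every rotation number]
There is a set $\Theta \subset (0,1)$ of full Lebesgue measure with the following property. Let $\theta \in \Theta$ and $d_0, d_\infty \geq 2$, and choose any points $t^-_1, \ldots, t^-_{d_0-1}$ and $t^+_1, \ldots, t^+_{d_\infty-1}$ in $\bbT$, with repetitions allowed. Then there is a rational map $f$ of degree $d_0 + d_\infty - 1$ such that
\begin{enumerate}[i)]
\item $0$ and $\infty$ are fixed points of local degrees $d_0$ and $d_\infty$;
\item $f$ has a Herman curve $\phi$ of rotation number $\theta$, with $0 \in \Omega^-$ and $\infty \in \Omega^+$; and
\item the other critical points of $f$ are the inner critical points $\phi(t^-_j)$ and the outer critical points $\phi(t^+_j)$, listed with multiplicity.
\end{enumerate}
\end{thmc}

Our definition of a Herman curve follows that of a degenerate Herman ring in \cite{YaF}, with round circles allowed. Lim \cite{Li1} asks instead that the curve not be contained in the closure of a rotation domain. The two definitions agree unless $f$ has a rotation domain with a boundary component that is not a Jordan curve, and no such rational map is known. We prove Theorem B for the first definition. The maps in Theorem C have no rotation domains, so that theorem holds for both.

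\subsection{Background}

The geometry of bounded type rotation domains was first brought under control by combining the real a priori bounds of Herman \cite{He} and \'Swi\c atek \cite{Sw} with quasiconformal surgery. This approach culminated in Zhang's theorem \cite{Zh} that an invariant Siegel disk of bounded type is a $K(d,\tau)$-quasidisk. Shishikura's surgery \cite{Sh} turns a Herman ring into two Siegel disks, and gives the following consequence (see \cite[\S 2.1]{Li1}).

\begin{thm}[Shishikura, Zhang]\label{old}
Each boundary component of an invariant Herman ring of bounded type is a quasicircle that contains a critical point. Its dilatation is bounded in terms of $d$, $\tau$, and a positive lower bound on the modulus of the ring.
\end{thm}

The surgery takes place inside the ring, so this estimate is lost as the modulus tends to $0$. Petersen \cite{Pe} extended the real bounds to holomorphic maps of quasicircles, but there the geometry of the curve is a hypothesis. The first bounds independent of the modulus are due to Lim. They concern rings of the {\it simplest configuration}: $f$ has degree $d_0 + d_\infty - 1$, the ring separates two superattracting fixed points of local degrees $d_0$ and $d_\infty$, and all other critical points lie on its boundary.

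\begin{thm}[Lim {\cite[Theorems A and C, Corollary B]{Li1}}]\label{lim}
Let $\theta$ be of type bounded by $\tau$.
\begin{enumerate}[i)]
\item The boundary components of a Herman ring of the simplest configuration with rotation number $\theta$ are quasicircles with dilatation depending only on $d_0$, $d_\infty$ and $\tau$.
\item The conclusion of Theorem C holds for $\theta$. Moreover, $\phi$ is a quasisymmetric parameterization of a quasicircle.
\end{enumerate}
\end{thm}

Theorem A removes every restriction on the configuration from part i). In \cite[\S 1.2]{Li1}, Lim conjectured that a limit of degenerating Herman rings of bounded type is always a Herman curve. Theorem B confirms this, in the sense explained above.

The realization of Herman curves for general $\theta$, $d_0$ and $d_\infty$ is stated as an open problem in \cite[\S 1.2]{Li2}. Outside bounded type, the examples we know of are the symmetric ones coming from Blaschke products, and the smooth curves of high type that F.~Yang \cite{YaF} constructed for cubic maps. Theorem C solves the problem for almost every $\theta$. We do not treat the remaining rotation numbers, or uniqueness.

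Our argument belongs to the near-degenerate regime of Kahn and Lyubich \cite{Ka}, \cite{KaLy}. Its plan is taken from J.~Yang's proof of local connectivity of Julia sets at Siegel boundaries \cite{YaJ}. The idea of spreading degeneration around an invariant curve appears in the work of Dudko and Lyubich on quadratic Siegel disks \cite{DuLy} and in \cite{Li1}; see \cite{DuLuZh} for the recent extension of \cite{DuLy} to higher degree. Theorem \ref{old} is used only for Theorem B, and Theorem \ref{lim} only for Theorem C.

\subsection{Strategy of proof}

In \cite{YaJ}, a domain is pulled back along an invariant circle for a closest return time, which keeps the degree bounded. Slits have to be cut to make this possible, but they change extremal widths only by a bounded additive amount. At a nearly degenerate scale, such errors are outweighed by a gain collected over many consecutive scales. The cost of the slits is estimated there by real a priori bounds, after the curve has been straightened by surgery.

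For a thin ring, neither side of the curve can be straightened in advance. We therefore uniformize the two sides separately, and record their geometry in two Liouville measures on $\bbT \times \bbT$. One step of the dynamics adds a {\it gain} measure and subtracts a {\it loss} measure. By cutting slits to the critical values, we bound the gain over an arc by the harmonic measure of its image, seen from the critical values. These errors are summable along an orbit, wherever the critical values are (Section \ref{sec:measures}).

Next, we pull back along the curve to bound the degeneration at one scale by the gain at nearby scales (Section \ref{sec:pull}). In the other direction, the total gain over any range of scales is bounded by the degeneration at the two ends of the range (Section \ref{sec:sum}). This step takes the place of the Covering Lemma in \cite{YaJ}. It rests on the fact that the loss measure is positive semi-definite. The two estimates together rule out large degeneration, and give a bound valid for every irrational $\theta$ (Section \ref{sec:bounds}). Theorem A is the bounded type case. Theorems B and C are deduced in Sections \ref{sec:degen} and \ref{sec:real}.

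\section{Liouville Measures of a Rotation Curve}\label{sec:measures}

Identify $\bbT$ with $\partial\bbD$ by $t \mapsto e^{2\pi i t}$. A rotation curve $\phi$ is {\it tame} if it extends to a quasiconformal homeomorphism of $\hC$, with no bound on the dilatation. The analytic invariant curves inside a rotation domain are tame, and so are the curves in Theorem \ref{lim} ii). In Sections \ref{sec:measures}--\ref{sec:bounds}, we fix $f \in \Rat_d$ and a tame rotation curve $\phi$ of $f$ with an arbitrary irrational rotation number $\theta$.

\begin{notn}
The letter $C$ denotes a positive constant that depends only on $d$, and may change from line to line. The distance between $x, y \in \bbT$ is written $\|x-y\|$. If $\mu$ is a measure on $\bbT\times\bbT$, then $\mu\{\cdots\}$ is the measure of the set of pairs $(x,y)$ satisfying the conditions in braces. For $E \subset \bbT \times \bbT$, we write $E + t$ for $E + (t,t)$.
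\end{notn}

\subsection{Basic properties}

Let $\psi^\pm : \overline\bbD \to \overline{\Omega^\pm}$ be Riemann maps, and let
$$
h^\pm := (\psi^\pm)^{-1} \circ \phi : \bbT \to \partial\bbD.
$$
Define $\Lambda^\pm$ as the pullback under $h^\pm \times h^\pm$ of the M\"obius invariant measure $|dz||dw|/|z-w|^2$ (compare \cite{Bo}). Let $\Lambda^\pm_\theta(E) := \Lambda^\pm(E + \theta)$. For these and later measures, a symbol without a superscript stands for the sum over both sides. For instance, $\Lambda := \Lambda^+ + \Lambda^-$.

\begin{lem}\label{linked}
Let $I, I', J, J' \subset \bbT$ be arcs with disjoint interiors that appear in this order around $\bbT$. Then on each side,
$$
\min\{\Lambda^\pm(I \times J), \; \Lambda^\pm(I' \times J')\} \leq \log 2.
$$
\end{lem}

\begin{proof}
We may enlarge $I'$ and $J'$ so that the four arcs cover $\bbT$. The two masses are then logarithms of cross-ratios of the images of the four endpoints under $h^\pm$. Ptolemy's identity gives
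\begin{equation}\label{eq:ptolemy}
e^{-\Lambda^\pm(I \times J)} + e^{-\Lambda^\pm(I' \times J')} = 1,
\end{equation}
so one of the two terms is at least $1/2$.
\end{proof}

The {\it energy} of a continuous function $u : \bbT \to \bbR$ is
$$
\cE(u) := \int (u(x) - u(y))^2 \, d\Lambda.
$$
By the Douglas formula \cite[Ch.~2]{Ah}, $\cE(u)/2\pi$ is the Dirichlet integral of the harmonic extension of $u \circ \phi^{-1}$ to $\Omega^+ \cup \Omega^-$. If it is finite, then this extension lies in $W^{1,2}(\hC)$. Indeed, a round circle is removable for continuous $W^{1,2}$ functions, and this property is quasiconformally invariant.

\begin{lem}\label{degree}
We have $\cE(u) \leq d \, \cE(u(\cdot - \theta))$.
\end{lem}

\begin{proof}
Assume that the right-hand side is finite, and let $U \in W^{1,2}(\hC)$ be the harmonic extension of $u(\cdot - \theta) \circ \phi^{-1}$. Then $U \circ f \circ \phi = u$, and the Dirichlet integral of $U \circ f$ over $\hC$ is $d$ times that of $U$. Apply the Dirichlet principle in $\Omega^+$ and in $\Omega^-$.
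\end{proof}

This is the only dynamical estimate in which the two sides interact.

\subsection{Transformation under the dynamics}

Call a compact set $E \subset \bbT$ {\it regular} if $\phi(E)$ contains no critical point of $f$.

\begin{prop}[Gain and loss]\label{gain loss}
There are symmetric nonnegative measures $\beta^\pm$ and $\eta^\pm$ on $\bbT \times \bbT$ with the following properties.
\begin{enumerate}[i)]
\item We have $\Lambda^\pm_\theta + \eta^\pm = \Lambda^\pm + \beta^\pm$, as well as $\eta^\pm \leq \Lambda^\pm$ and $\beta^\pm \leq \Lambda^\pm_\theta$.
\item For $r > 0$, we have $\eta^\pm\{\|x-y\| \geq r\} = \beta^\pm\{\|x-y\| \geq r\} < \infty$.
\item If $E$ is a Borel subset of a regular set, then $\eta^\pm(E \times \bbT) = \beta^\pm(E \times \bbT) < \infty$.
\item If $u$ is a bounded complex Borel function supported on a regular set, then
$$
\int u(x)\overline{u(y)} \, d\eta^\pm \geq 0.
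$$
\end{enumerate}
\end{prop}

\begin{proof}
Fix a side, and omit the superscript in this proof. Let
$$
Y := \psi^{-1}(\Omega \cap f^{-1}(\Omega))
\quad\text{and}\quad
F := \psi^{-1} \circ f \circ \psi : Y \to \bbD.
$$
Since $f^{-1}(\Omega)$ is disjoint from $\Gamma$, the set $\psi(Y)$ is a union of components of $f^{-1}(\Omega)$. Hence $F$ is proper. Let $S$ be the complement in $\partial\bbD$ of the finitely many points that correspond to critical points of $f$. Near each point of $S$, the set $Y$ coincides with $\bbD$, and $F$ extends conformally by reflection. On $S$, it agrees with the circle homeomorphism $g$ given by $g(h(t)) = h(t+\theta)$.

Let $G$ and $G_Y$ be the Green functions of $\bbD$ and $Y$, where $G_Y = 0$ for points in different components. Since $F$ is proper,
\begin{equation}\label{eq:green}
G(F(z), \zeta) = \sum_{F(w) = \zeta} G_Y(z,w),
\end{equation}
with preimages counted according to multiplicity. Thus, the symmetric kernels
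$$
k_\eta(z,w) := G(z,w) - G_Y(z,w)
\quad\text{and}\quad
k_\beta(z,w) := G(F(z),F(w)) - G_Y(z,w)
$$
are nonnegative. They have no singularities near $S \times S$, because $g$ is injective and $F$ is locally injective along $S$. They are harmonic in each variable there, and vanish when either variable lies on $S$. So they extend real analytically across $S \times S$. With $\partial_z$ and $\partial_w$ denoting inward normal derivatives, define
$$
\eta := \tfrac12 \partial_z\partial_w k_\eta \, |dz||dw|
\quad\text{and}\quad
\beta := \tfrac12 \partial_z\partial_w k_\beta \, |dz||dw|
$$
on $S \times S$, and transfer these measures to $\bbT \times \bbT$ by $h$. (They are differences of Brownian excursion measures, see \cite{La}.)

Claim i) holds because $\frac12\partial_z\partial_w G = |z-w|^{-2}$ and $\partial_z\partial_w G_Y \geq 0$ for $z \neq w$. The set $\{\|x-y\| \geq r\}$ has finite $\Lambda$-mass and is invariant under translation by $\theta$. Hence, i) implies ii).

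For iii), write $z = e^{is}$ and $w = e^{it}$, and let $g$ also denote a lift of $g$ to these angular coordinates. The densities of $\eta$ and $\beta$ are continuous near $w = z \in S$, and are bounded elsewhere by those of $\Lambda$ and $\Lambda_\theta$. So their integrals in $t$ are finite, locally uniformly in $z \in S$. By i), the density of $\beta - \eta$ is
$$
\frac{\partial}{\partial t}\left(\frac{g'(s)}{2}\cot\frac{g(s) - g(t)}{2} - \frac12\cot\frac{s-t}{2}\right).
$$
The poles at $t = s$ cancel. Moreover, $g$ is monotone, continuous, and smooth off a discrete set. Hence, the expression in parentheses is a periodic and absolutely continuous function of $t$, and its derivative has integral $0$.

For iv), recall that if $\rho$ is real, smooth and compactly supported in $Y$, then
$$
\iint G_Y(z,w)\rho(z)\rho(w) = \sup_{\xi \in C^\infty_c(Y)}\left(2\int \xi\rho - \frac{1}{2\pi}\int|\nabla\xi|^2\right).
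$$
The supremum can only grow when $Y$ is replaced by $\bbD$. Thus, the continuous real symmetric kernel $k_\eta$ is positive semi-definite on $Y \times Y$. In particular, for $r<1$ close to $1$,
$$
\iint k_\eta(rz, rw) \, u(h^{-1}(z)) \, \overline{u(h^{-1}(w))} \, |dz||dw| \geq 0.
$$
Divide by $2(1-r)^2$ and let $r \to 1$.
\end{proof}

\subsection{Cutting slits}

For a critical value $v$ of $f$, let $\omega_v$ be the harmonic measure on $\Gamma$ seen from $v$ in the side that contains $v$. If $v \in \Gamma$, let $\omega_v$ be the unit mass at $v$. Define a measure on $\bbT$ by
$$
\kappa(E) := \sum_v \omega_v(\phi(E + \theta)).
$$
Then $2 \leq \kappa(\bbT) \leq 2d-2$. A closed arc $I$ is {\it light} if $\kappa(I) \leq 1/2$. A light arc is regular, and is not all of $\bbT$.

The next estimate handles critical values in arbitrary position. In \cite{Zh}, a similar role is played by the relative Schwarz lemma of Buff and Ch\'eritat.

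\begin{prop}[Cost of slits]\label{slits}
If $I$ is light, then $\beta(I \times I) \leq C\kappa(I)$.
\end{prop}

\begin{proof}
Fix a side, and keep the notation of the previous proof. Identify the target $\bbD$ of $F$ conformally with the strip $\Sigma := \{0 < \operatorname{Im} z < \pi\}$, so that the interior of $h(I + \theta)$ becomes $\bbR$. A critical value $v \in \Omega$ then lies at height $\pi(1-\delta_v)$, where
$$
\delta_v := \omega_v(\phi(I+\theta)) \leq 1/2.
$$
Cut a vertical slit from each such $v$ to the top of $\Sigma$, and let $U$ be the remaining domain.

The domain $U$ is simply connected and contains no critical values. Hence, the branch of $F^{-1}$ that agrees with $g^{-1}$ along $\bbR$ extends to a univalent map $U \to Y$. It follows that $G_Y(z,w) \geq G_U(F(z),F(w))$ near the interior of $h(I)$, and so
$$
k_\beta(z,w) \leq (G_\Sigma - G_U)(F(z), F(w)).
$$
Let $P$ be the harmonic measure of $\bbR$ in $\Sigma$ minus the harmonic measure of $\bbR$ in $U$. That is,
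$$
P(z) = \frac{1}{2\pi}\int_\bbR \partial_w(G_\Sigma - G_U)(z,w) \, dw.
$$
By conformal invariance and Fatou's lemma,
\begin{equation}\label{eq:flux}
\beta^\pm(I \times I) \leq \pi\int_\bbR \frac{\partial P}{\partial y}(x) \, dx.
\end{equation}

The function $P$ is bounded and harmonic in $U$. It vanishes on $\partial\Sigma$, and is at most $\delta_v$ on the slit of $v$. Let $p_v$ be the harmonic measure in $\Sigma$ of the segment of length $2$ on the top of $\Sigma$ centered above $v$. The slit lies in the upper half of $\Sigma$, so $p_v \geq c_0$ on it for an absolute constant $c_0>0$. By the maximum principle,
$$
P \leq c_0^{-1}\sum_v \delta_v p_v.
$$
The translates of $p_v$ by $2\bbZ$ add up to $y/\pi$, so the integral of $\partial p_v/\partial y$ over $\bbR$ is $2/\pi$. Hence, the right-hand side of \eqref{eq:flux} is at most $2c_0^{-1}\kappa(I)$.
\end{proof}

\section{Pulling Back Along the Curve}\label{sec:pull}

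\subsection{Combinatorics on the circle}

Let $p_n/q_n$ be the convergents of $\theta$, so that $q_0 = 1$, $q_1 = a_1$ and $q_{n+1} = a_{n+1}q_n + q_{n-1}$. Denote
$$
s_n := 1/q_n
\quad\text{and}\quad
A_n := q_{n+1}/q_n \leq a_{n+1} + 1.
$$
Recall that
\begin{equation}\label{eq:cf}
s_{n+2} \leq s_n/2
\quad\text{and}\quad
s_{n+1}/2 < |q_n\theta - p_n| < s_{n+1}.
\end{equation}
For $0 \leq j < q_n$, the point $j\theta$ is within $s_n$ of $jp_n/q_n$. Hence, an arc of length $rs_n$ contains at most $r+3$ of these $q_n$ points.

If $q_n \geq 2$, a {\it bump of scale $n$} is a function
$$
u(x) = \max\{0, \; 1 - 2\dist(x, J)/s_n\},
$$
where $J$ is a closed arc of length $s_n/2$. Its support is the concentric arc $3J$ of three times the length. Define the {\it degeneration} and the {\it gain at scale $n$} by
$$
W_n := \sup\{\cE(u) \; | \; u \text{ is a bump of scale } n\}
\quad\text{and}\quad
\sigma_n := \beta\{s_{n+1} \leq \|x-y\| < 3s_n\}.
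$$
We set $W_n := 0$ if $q_n = 1$ or $n<0$.

For a round circle, the energy of a bump is bounded by an absolute constant. Since $\phi$ is tame and Dirichlet integrals are quasi-invariant,
\begin{equation}\label{eq:finite}
\sup_n W_n < \infty.
\end{equation}
If $I$ is an arc of length $s_n$, then using the bumps over the two halves of $I$, we obtain
\begin{equation}\label{eq:long}
\Lambda\{x \in I, \; \|x-y\| \geq s_n\} \leq 2W_n.
\end{equation}
The same bound holds for $\Lambda_\theta$, and hence for $\beta$ and $\eta$.

\subsection{Spreading degeneration}

We first compare the worst place at a given scale with the average place.

\begin{prop}\label{spread}
For $n \geq 0$, we have
$$
W_n \leq C + C\int \min\{s_n, \; \|x-y\|^2/s_n\} \, d\Lambda.
$$
\end{prop}

\begin{proof}
Let $u$ be a bump of scale $n$. Let $u_j := u(\cdot - j\theta)$, and let $I_j$ be the support of $u_j$. Each point of $\bbT$ lies in at most $5$ of the arcs $I_j$ with $0 \leq j < q_n$. Thus,
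$$
\sum_{0 \leq j < q_n}\kappa(I_j) \leq 10d,
$$
and at most $20d$ of these arcs fail to be light.

Suppose that $I_j$ is light. By Proposition \ref{gain loss} i),
$$
\cE(u_j) - \cE(u_{j+1}) = \int (u_j(x) - u_j(y))^2 \, d(\eta - \beta).
$$
Expand the square. By Proposition \ref{gain loss} iii), all terms are finite, and $u_j(x)^2$ and $u_j(y)^2$ contribute nothing. So Proposition \ref{slits} gives
$$
\cE(u_j) - \cE(u_{j+1}) = 2\int u_j(x)u_j(y) \, d(\beta - \eta) \leq 2\beta(I_j \times I_j) \leq C\kappa(I_j).
$$
If $I_j$ is not light, we use the bound $\cE(u_j) \leq d\,\cE(u_{j+1})$ of Lemma \ref{degree}. Altogether,
$$
\cE(u) \leq d^{20d}(\cE(u_j) + C)
\quad\text{for}\quad
0 \leq j < q_n.
$$
Now average over $j$. For fixed $x$ and $y$, at most $10$ of the numbers $(u_j(x) - u_j(y))^2$ are nonzero, and each is at most $\min\{1, 4\|x-y\|^2/s_n^2\}$. This gives the claim.
\end{proof}

\subsection{Linking with the closest return}

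A pair of arcs is linked with its own closest return. By Lemma \ref{linked}, almost all of its mass has to be lost before that return.

\begin{prop}\label{return}
For $k \geq 0$, we have
$$
\Lambda\{2s_{k+1} \leq \|x-y\| < 2s_k\} \leq q_k(\sigma_k + CA_k^2).
$$
\end{prop}

\begin{proof}
Let $s := s_{k+1}$. We may assume that $s \leq 1/4$, since otherwise the set is empty. Divide $\bbT$ into arcs of length $s/4$, and consider the products $Q = I \times J$ of these arcs that meet the given set. There are at most $Cq_{k+1}A_k = Cq_kA_k^2$ of them. On each one, we have $3s/2 \leq \|x-y\| < 3s_k$.

By \eqref{eq:cf}, the arcs $I$, $I + q_k\theta$, $J$, $J + q_k\theta$ are disjoint, and appear in this order in one of the two directions around $\bbT$. By Lemma \ref{linked}, on each side, either $Q$ or $Q + q_k\theta$ has mass at most $\log 2$. Proposition \ref{gain loss} i) gives $\Lambda^\pm(E) \leq \Lambda^\pm(E + \theta) + \eta^\pm(E)$. So in either case,
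$$
\Lambda^\pm(Q) \leq \log 2 + \sum_{0 \leq j < q_k}\eta^\pm(Q + j\theta).
$$
Sum over both sides and over all $Q$. For fixed $j$, the sets $Q + j\theta$ overlap only in null sets, and lie in $\{s_{k+1} \leq \|x-y\| < 3s_k\}$. By Proposition \ref{gain loss} ii), the $\eta$-mass of this set is $\sigma_k$.
\end{proof}

\begin{cor}[Gain controls degeneration]\label{gain controls}
For $n \geq 0$, we have
$$
W_n \leq C\sum_{k \geq 0} 2^{-|k-n|/2}(\sigma_k + A_k^2).
$$
\end{cor}

\begin{proof}
The sets in Proposition \ref{return} cover the complement of the diagonal. By \eqref{eq:cf},
$$
q_k\min\{s_n, \; 4s_k^2/s_n\} \leq 4\min\{s_n/s_k, \; s_k/s_n\} \leq C2^{-|k-n|/2}.
$$
Substitute this into Proposition \ref{spread}. The additive constant is absorbed by $A_n^2 \geq 1$.
\end{proof}

\section{Summing the Gain Over Many Scales}\label{sec:sum}

In this section, we prove a converse to Corollary \ref{gain controls}. It is essential that the coefficient of $W_n + W_N$ below does not depend on the number of scales.

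\begin{prop}[Degeneration controls total gain]\label{total gain}
For $0 \leq n < N$, we have
$$
\sum_{k=n}^{N-1}\sigma_k \leq C\left(W_n + W_N + (q_N/q_n)^2\right).
$$
\end{prop}

For the rest of this section, fix one side, and write $\Lambda$, $\beta$ and $\eta$ for the measures of that side. Denote $a := s_n$ and $b := s_N$.

\subsection{Good and bad arcs}

For $r \in \{a,b\}$, divide $\bbT$ into $1/r$ closed arcs of length $r$, which we call {\it $r$-arcs}. An $r$-arc $P$ is {\it good} if its closed $3r$-neighborhood $P^*$ is a light arc, and {\it bad} otherwise. Let $Z_r$ be the union of the bad $r$-arcs. The closure of $\bbT \setminus Z_r$ is regular.

Each point lies in at most $8$ of the sets $P^*$. Hence, there are at most $32d$ bad $r$-arcs, and by Proposition \ref{slits},
\begin{equation}\label{eq:good}
\beta\{x \notin Z_r, \; \|x-y\| < 3r\} \leq \sum_{P \text{ good}}\beta(P^* \times P^*) \leq C.
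\end{equation}
By \eqref{eq:long}, we also have
\begin{equation}\label{eq:bad}
(\beta + \eta)\{x \in Z_b, \; \|x-y\| \geq b\} \leq CW_N.
\end{equation}

\begin{lem}\label{short loss}
We have $\eta\{x \notin Z_b, \; \|x-y\| < 3b\} \leq C(1 + W_N)$.
\end{lem}

\begin{proof}
By Proposition \ref{gain loss} ii) and iii), the measures $\eta$ and $\beta$ give the same finite mass to $E_1 := \{x \notin Z_b\}$, and also to $E_2 := \{\|x-y\| \geq 3b\}$. Subtracting, we obtain
$$
\eta(E_1 \setminus E_2) - \eta(E_2 \setminus E_1) = \beta(E_1 \setminus E_2) - \beta(E_2 \setminus E_1).
$$
Thus, $\eta(E_1 \setminus E_2) \leq \beta(E_1 \setminus E_2) + \eta(E_2 \setminus E_1)$. Apply \eqref{eq:good} and \eqref{eq:bad}.
\end{proof}

\subsection{Applying positivity}

Let $Z'_a$ be the closed $a$-neighborhood of $Z_a$, and let $X$ be the union of the good $b$-arcs that meet $Z'_a$. There are at most $Ca/b$ such arcs. We show that the loss on $X \times X$ is controlled by its part near the diagonal. The argument is the one behind Hoffman's eigenvalue bound for the chromatic number \cite{Ho}.

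\begin{lem}\label{color}
We have $\eta(X \times X) \leq C(W_N + (a/b)^2)$.
\end{lem}

\begin{proof}
Form a graph whose vertices are the $b$-arcs in $X$. Join $P$ and $P'$ if they are disjoint and $\Lambda(P \times P') > \log 2$. Draw the edges as chords of a disk. By Lemma \ref{linked}, no two chords cross. Hence, the graph is a subgraph of a triangulated polygon, and its vertices can be colored by the three cube roots of unity so that joined vertices have different colors.

Let $u$ be equal to the color on each of these arcs, and to $0$ off $X$. The real part of $u(x)\overline{u(y)}$ is $1$ on the set $E \subset X \times X$ of pairs with equal colors, and $-1/2$ on the rest of $X \times X$. So Proposition \ref{gain loss} iv) gives
$$
\eta(X \times X) \leq 3\eta(E).
$$
Let $P$ and $P'$ have the same color. If they are equal or adjacent, then $\|x-y\| \leq 2b$ on $P \times P'$. By Lemma \ref{short loss}, the total $\eta$-mass of all such products is at most $C(1+W_N)$. Otherwise, $\eta(P \times P') \leq \Lambda(P \times P') \leq \log 2$, since $P$ and $P'$ are not joined. There are at most $C(a/b)^2$ such products.
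\end{proof}

\begin{proof}[Proof of Proposition \ref{total gain}]
By \eqref{eq:cf}, a number lies in at most $5$ of the intervals $[s_{k+1}, 3s_k)$. So it suffices to bound $\beta\{b \leq \|x-y\| < 3a\}$. The pairs with $x \notin Z_a$ contribute at most $C$ by \eqref{eq:good}. Those with $x \in Z_b$ contribute at most $CW_N$ by \eqref{eq:bad}. By Proposition \ref{gain loss} iii), the others contribute at most
\begin{align*}
\beta((Z_a \setminus Z_b) \times \bbT) &= \eta((Z_a \setminus Z_b) \times \bbT)\\
&\leq \eta(X \times X) + \eta\{x \in Z_a, \; y \notin Z'_a\} + \eta\{x \notin Z_b, \; y \in Z_b\}.
\end{align*}
The first term is bounded by Lemma \ref{color}. The second is at most $CW_n$ by \eqref{eq:long}. In the third, the pairs with $\|x-y\| < 3b$ are bounded by Lemma \ref{short loss}, and the others by \eqref{eq:bad} and the symmetry of $\eta$.
\end{proof}

\section{A Priori Bounds}\label{sec:bounds}

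\subsection{Bounds for an arbitrary rotation number}

For an integer $L \geq 5$ and $n \geq 0$, define
\begin{equation}\label{eq:weight}
w_n = w_n(\theta, L) := \sup_{k \geq 0} \; a_{k+1}^{4L+2} \, e^{-|k-n|/L} \in [1, \infty].
\end{equation}
Observe that
\begin{equation}\label{eq:slow}
w_k \leq e^{|k-n|/L}w_n
\quad\text{and}\quad
A_k^2 \leq 4w_k.
\end{equation}

\begin{thm}[Bounded degeneration]\label{main}
There exist $L$ and $C$, depending only on $d$, such that every tame rotation curve of a rational map of degree $d$ satisfies
$$
W_n \leq Cw_n(\theta, L)
\quad\text{for}\quad
n \geq 0.
$$
\end{thm}

\begin{proof}
Let $L \geq 5$ be an integer to be chosen at the end. Until then, $C$ is independent of $L$, and $C_L$ denotes a constant depending on $d$ and $L$. We may assume that $w_n$ is finite for one, and hence all, $n$. Let
$$
M := \sup_{k \geq 0}\sigma_k/w_k.
$$
This number is finite by \eqref{eq:finite}, \eqref{eq:slow}, and Proposition \ref{total gain} with $N = n+1$.

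Since $e^{1/L}2^{-1/2} < 0.9$, Corollary \ref{gain controls} and \eqref{eq:slow} give
\begin{equation}\label{eq:step 1}
W_n \leq C\sum_{k \geq 0}2^{-|k-n|/2}\sigma_k + Cw_n \leq C(M+1)w_n.
\end{equation}

Fix $m \geq 0$. If $\max\{m-L, 0\} \leq n < N \leq m+L+1$, then
\begin{equation}\label{eq:error}
(q_N/q_n)^2 \leq \max_{|k-m| \leq L}(2a_{k+1})^{4L+2} \leq C_Lw_m.
\end{equation}
Apply Proposition \ref{total gain} to the largest such range, and estimate the two end terms by \eqref{eq:step 1}. We obtain
$$
\sum_{|k-m| \leq L}\sigma_k \leq (CM + C_L)w_m.
$$
Next, sum the first inequality in \eqref{eq:step 1} over $|n-m| \leq L$. This yields
\begin{align*}
\sum_{|n-m| \leq L}W_n &\leq C\sum_{|k-m| \leq L}\sigma_k + C\sum_{|k-m| > L}2^{-(|k-m|-L)/2}\sigma_k + C_Lw_m\\
&\leq (CM + C_L)w_m,
\end{align*}
where we used $\sigma_k \leq e^{|k-m|/L}Mw_m$ in the second sum.

Lastly, for $1 \leq j \leq L$, Proposition \ref{total gain} and \eqref{eq:error} give
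$$
\sigma_m \leq C(W_{m-j} + W_{m+j}) + C_Lw_m.
$$
If $j > m$, we use the range starting at $0$, and recall that $W_0 = 0$. Averaging over $j$, we conclude that
$$
\sigma_m \leq \left(CM/L + C_L\right)w_m.
$$
Since $m$ is arbitrary, $M \leq CM/L + C_L$. Choose $L \geq 2C$. Then $M \leq 2C_L$, and the theorem follows from \eqref{eq:step 1}.
\end{proof}

\subsection{Bounded type rotation numbers}

\begin{cor}\label{uniform qc}
Let $\phi$ be a tame rotation curve of a rational map of degree $d$, with rotation number of type bounded by $\tau$. Then $\phi$ extends to a $K(d,\tau)$-quasiconformal homeomorphism of $\hC$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, we have $W_n \leq W$ for all $n$, where $W = W(d,\tau)$. Let $I$ and $J$ be opposite arcs cut out by a harmonic quadruple of points on $\bbT = \partial\bbD$. That is, the integral of $\pi^2/\sin^2\pi(x-y)$ over $I \times J$ is $\log 2$. Assume that $\ell := |I| \leq |J|$, and let $r := \dist(I,J)$. Then
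$$
\log 2 \geq \int_0^\ell\!\int_0^\ell\frac{dx\,dy}{(x+y+r)^2} = \log\frac{(\ell+r)^2}{r(2\ell+r)},
$$
which forces $r \geq \ell/4$. Choose $n \geq 1$ with $s_n \leq r < s_{n-1} \leq (\tau+1)s_n$. Then $I$ is covered by $4(\tau+1)$ arcs of length $s_n$. By \eqref{eq:long},
$$
\Lambda^\pm(I \times J) \leq 8(\tau+1)W.
$$
The same bound holds for the other pair of opposite arcs. By \eqref{eq:ptolemy}, the cross-ratio of the image of any harmonic quadruple under $h^\pm$ therefore stays in a compact set of nondegenerate values that depends only on $d$ and $\tau$.

Apply this to the quadruples $(x-t, x, x+t, \infty)$ in half-plane coordinates in which $h^\pm$ fixes $\infty$. We see that $h^\pm$ is uniformly quasisymmetric. By the Beurling-Ahlfors theorem \cite{BeAh}, $h^-$ and $h^+$ extend to $K(d,\tau)$-quasiconformal maps onto $\bbD$ from $\bbD$ and $\hC \setminus \overline\bbD$ respectively. Their compositions with $\psi^-$ and $\psi^+$ both equal $\phi$ on $\partial\bbD$. Since $\partial\bbD$ is removable, they form the required extension.
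\end{proof}

\begin{proof}[Proof of Theorem A]
Let $1 < r < r' < R$. The restrictions of $\chi$ to the circles of radii $r$ and $r'$ are tame rotation curves. Use Corollary \ref{uniform qc} to extend the first to $\{|z| < r\}$ and the second to $\{|z| > r'\}$. Together with $\chi$ on $\{r \leq |z| \leq r'\}$, this gives a $K(d,\tau)$-quasiconformal homeomorphism of $\hC$. As $r \to 1$ and $r' \to R$, these maps all agree on a fixed open set. Hence, a subsequence converges to a $K(d,\tau)$-quasiconformal homeomorphism that extends $\chi$.
\end{proof}

\section{Limits of Degenerating Herman Rings}\label{sec:degen}

Let $f_i \to f$ and $H_i$ be as in Theorem B. Let $\chi_i : \hC \to \hC$ be the extended linearizing map given by Theorem A. It conjugates the rotation by $\theta_i$ on $\{1 \leq |z| \leq R_i\}$ to $f_i$ on $\overline{H_i}$, and $R_i \to 1$. We pass to subsequences without further mention. In particular, we may assume that $\theta_i \to \theta$, where $\theta$ is again irrational of type bounded by $\tau$.

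\begin{lem}
The maps $\chi_i$ converge uniformly to a $K(d,\tau)$-quasiconformal homeomorphism $\chi$.
\end{lem}

\begin{proof}
By compactness of quasiconformal maps, the only alternative is that $\chi_i$ converges to a constant $p$, locally uniformly away from one point $z_0$. Consider the relation
$$
\chi_i(z) = f_i \circ \chi_i(e^{-2\pi i\theta_i}z)
\quad\text{for}\quad
1 \leq |z| \leq R_i.
$$
It shows first that $f(p) = p$, and then that $\chi_i \to p$ also on the part of this annulus near $z_0$. Thus, $\overline{H_i}$ shrinks to $p$.

For $i$ large, an invariant curve in $H_i$ then bounds a small disk $D_i$. Its image $f_i(D_i)$ is small, and has its boundary in $\partial D_i$. Hence $f_i(D_i) \subset D_i$, and $D_i$ lies in the Fatou set of $f_i$. This is impossible, since $D_i$ contains a component of $\partial H_i$.
\end{proof}

Consequently, $\overline{H_i}$ converges to the quasicircle $\Gamma := \chi(\partial\bbD)$, which is a rotation curve of $f$.

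\begin{lem}\label{bubbles}
For each side $\Omega^\pm$ of $\Gamma$, the set $f^{-1}(\Gamma) \cap \Omega^\pm$ accumulates at a point of $\Gamma$.
\end{lem}

\begin{proof}
By symmetry, it suffices to consider $\Omega^+$. Let $\Omega^+_i := \chi_i(\{|z| > R_i\})$ and $\Gamma_i := \partial\Omega_i^+$. By Theorem \ref{old}, there is a critical point $c_i \in \Gamma_i$. Let $\alpha_i$ be the image under $\chi_i$ of the radial segment from $\chi_i^{-1}(f_i(c_i))$ to $0$.

The arc $\alpha_i$ has at least two lifts under $f_i$ that start at $c_i$ and are otherwise disjoint near $c_i$. They meet $\Gamma_i$ only at $c_i$. Near $c_i$, the complement of $\overline{\Omega^+_i}$ coincides with $H_i$, where $f_i$ is injective. Hence, one of the lifts lies in $\overline{\Omega_i^+}$. These lifts converge to a continuum $E \subset \overline{\Omega^+}$ that contains $c := \lim c_i \in \Gamma$, and $f(E)$ is a nondegenerate arc in $\Omega^- \cup \{f(c)\}$.

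Thus, there are points of $\Omega^+$ arbitrarily close to $c$ that map into $\Omega^-$. There are also such points that map into $\Omega^+$, namely those next to noncritical points of $\Gamma$. So every connected one-sided neighborhood of $c$ in $\Omega^+$ meets $f^{-1}(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The accumulation points given by Lemma \ref{bubbles} are an outer and an inner critical point. Since $f|_\Gamma$ is minimal, $\Gamma$ lies either in the Julia set or in a rotation domain. The presence of a critical point excludes the second case.

Suppose that $\Gamma$ is a boundary component of a rotation domain $U$. Since $\partial U$ has at most two components, $U$ contains a one-sided neighborhood of $\Gamma$. By Lemma \ref{bubbles}, $U$ then meets $f^{-1}(\Gamma)$, which lies in the Julia set. This is a contradiction.
\end{proof}

\section{Herman Curves of Unbounded Type}\label{sec:real}

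\subsection{Compactness of rotation curves}

Let $\Theta$ be the set of irrational $\theta \in (0,1)$ such that
$$
\liminf_{n \to \infty}w_n(\theta, L) < \infty
\quad\text{for every}\quad
L \geq 5.
$$

\begin{lem}
The set $\Theta$ has full Lebesgue measure.
\end{lem}

\begin{proof}
For every $k$, the set $\{a_k > t\}$ has measure at most $2/t$. Fix $L$, and let $\gamma := 4L+2$. By \eqref{eq:weight}, the set $\{w_n > M\}$ has measure at most
$$
\sum_{k \geq 0}2(Me^{|k-n|/L})^{-1/\gamma} \leq C_LM^{-1/\gamma}.
$$
By Fatou's lemma, the same bound holds for the set $\{\liminf w_n > M\}$. Let $M \to \infty$.
\end{proof}

Fix $\theta \in \Theta$, and consider the bounded type approximations
$$
\theta_i := [a_1, \ldots, a_i, 1, 1, \ldots].
$$
We use the spherical metric on $\hC$.

\begin{prop}\label{compact}
Let $\phi_i$ be a tame rotation curve with rotation number $\theta_i$ of a rational map of degree $d$. Suppose that $\phi_i$ maps $0$, $1/3$ and $2/3$ to three given distinct points. Then a subsequence of $\phi_i$ converges uniformly to an embedding $\phi : \bbT \to \hC$.
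\end{prop}

\begin{proof}
We have $w_n(\theta_i, L) \leq w_n(\theta, L)$, and the scale $s_n$ is the same for $\theta_i$ and $\theta$ when $i \geq n$. By Theorem \ref{main}, there are a constant $M$ and an infinite set $\mathcal N$ such that $W_n \leq M$ for $\phi_i$ whenever $n \in \mathcal N$ and $i \geq n$. We may assume that $s_n < 1/6$ for $n \in \mathcal N$.

Let $J$ be an arc of length $s_n/2$ with $n \in \mathcal N$. The bump over $J$ shows that the condenser formed by $\phi_i(J)$ and $\phi_i(\overline{\bbT \setminus 3J})$ has capacity at most $M$. The capacity between two continua tends to infinity, uniformly, as the ratio of their distance to the smaller diameter tends to $0$ (see \cite{Va}). The second continuum contains two of the three given points. Hence, there exists $c > 0$, independent of $n$, $i$ and $J$, such that
\begin{equation}\label{eq:separate}
\dist(\phi_i(J), \phi_i(\bbT \setminus 3J)) \geq c\diam\phi_i(J)
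\quad\text{for}\quad
i \geq n.
\end{equation}

Given $m$, choose $n_1 < \ldots < n_m$ in $\mathcal N$ with $s_{n_{k+1}} < s_{n_k}/3$. Let $J_k$ be the arc of length $s_{n_k}/2$ centered at a point $t \in \bbT$, and let $x_k$ be one of its endpoints. For $i \geq n_m$, the $m$ points $\phi_i(x_k)$ are at mutual distance at least $c\diam\phi_i(J_m)$ by \eqref{eq:separate}. Comparing areas, we obtain
$$
\diam\phi_i(J_m) \leq C/(c\sqrt m),
$$
uniformly in $t$. So the sequence $\phi_i$ is equicontinuous, and a subsequence converges to a nonconstant map $\phi$.

The limit also satisfies \eqref{eq:separate}. If $\phi(x) = \phi(y)$ with $x \neq y$, choose $J$ centered at $x$ with $y \notin 3J$. Then $\phi$ is constant on $J$. Thus, a fiber of $\phi$ with more than one point would be both open and closed in $\bbT$. Hence, $\phi$ is injective.
\end{proof}

\subsection{Proof of the realization theorem}

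Let $d := d_0 + d_\infty - 1$. Let $f_i$ and $\phi_i$ be given by Theorem \ref{lim} ii) for the rotation number $\theta_i$ and the prescribed points $t_j^\pm$. Conjugating by M\"obius maps and passing to a subsequence, we may assume by Proposition \ref{compact} that $\phi_i$ converges uniformly to an embedding $\phi$ with image $\Gamma$. By Rad\'o's theorem \cite[Theorem 2.11]{Po}, suitably normalized Riemann maps of the sides $\Omega_i^\pm$ converge uniformly on $\overline\bbD$ to Riemann maps of the sides $\Omega^\pm$ of $\Gamma$. Denote the superattracting fixed points of $f_i$ by $z_i^\pm \in \Omega_i^\pm$. We may assume that $z_i^\pm \to z^\pm \in \overline{\Omega^\pm}$.

\begin{lem}\label{centers}
We have $z^\pm \in \Omega^\pm$.
\end{lem}

\begin{proof}
Let $g_i^\pm : \hC \to \hC$ be a continuous map that equals $f_i$ on $\overline{\Omega_i^\pm}$, and is a homeomorphism of the opposite side. The degree of $g_i^\pm$ is the number of $f_i$-preimages of $z_i^\pm$ in $\Omega_i^\pm$, counted with multiplicity. So $\deg g_i^- \geq d_0$ and $\deg g_i^+ \geq d_\infty$. On the other hand, counting the preimages of one point of $\Omega_i^+$ under both maps gives
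$$
\deg g_i^- + \deg g_i^+ = d + 1 = d_0 + d_\infty.
$$
Hence, $z_i^\pm$ is its own only preimage in $\Omega_i^\pm$.

Apply \eqref{eq:green} using a Riemann map that sends $0$ to $z_i^\pm$. We get $G(F(z), 0) \leq d\,G(z,0)$ on $Y$, and so $|g'| \leq d$ on $S$. In other words, if $\omega_i$ is the pullback under $\phi_i$ of the harmonic measure seen from $z_i^\pm$, then
$$
\omega_i(I + \theta_i) \leq d\,\omega_i(I)
$$
for every arc $I$. If $z^\pm = \phi(t)$, then $\omega_i$ converges weakly to the unit mass at $t$. This violates the inequality for a short arc $I$ centered at $t - \theta$.
\end{proof}

\begin{lem}\label{no drop}
A subsequence of $f_i$ converges in $\Rat_d$.
\end{lem}

\begin{proof}
The critical values of $f_i$ are $z_i^\pm$ and $\phi_i(t_j^\pm + \theta_i)$. By Lemma \ref{centers} and the injectivity of $\phi$, distinct critical values have distinct limits. Let $V$ be the set of these limits. Choose quasiconformal maps $\xi_i \to \operatorname{id}$, with dilatation tending to $1$, that send each critical value of $f_i$ to its limit.

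There are only finitely many isomorphism classes of degree $d$ coverings of $\hC$ branched over $V$. So along a subsequence,
$$
\xi_i \circ f_i = R \circ \zeta_i
$$
for a fixed $R \in \Rat_d$ and homeomorphisms $\zeta_i$, which are quasiconformal with dilatation tending to $1$. Since $R(\zeta_i(\phi_i(t))) \to \phi(t + \theta)$, the images under $\zeta_i$ of the three normalizing points stay apart. Hence, a subsequence of $\zeta_i$ converges uniformly to a M\"obius map $\zeta$, and $f_i \to R \circ \zeta$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $f$ be the limit given by Lemma \ref{no drop}. Then $\phi$ is a rotation curve of $f$ with rotation number $\theta$. Distinct critical points of $f_i$ have distinct limits. So the critical points of $f$ are the fixed points $z^\pm$ and the points $\phi(t_j^\pm)$, with the same local degrees as for $f_i$.

The outer multiplicity of a critical point $c \in \Gamma$ is the number of lifts at $c$ of a short radial arc from $f(c)$ into $\Omega^-$ that end in $\Omega^+$. The corresponding arcs for $f_i$ converge, and so do their lifts. The far endpoints of the limiting lifts are not on $\Gamma$. Hence, this number is the same as for $f_i$. The same argument applies to inner multiplicities. After moving $z^-$ and $z^+$ to $0$ and $\infty$, we obtain i) and iii).

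As in the proof of Theorem B, the curve $\Gamma$ lies in the Julia set, since it contains a critical point. The boundary of a rotation domain lies in the closure of the postcritical set \cite[Theorem 11.17 and Lemma 15.7]{Mi}, which is $\Gamma \cup \{0, \infty\}$. So a rotation domain of $f$ would have its boundary in $\Gamma$, and would be equal to $\Omega^-$ or $\Omega^+$. Each of these contains a superattracting fixed point. Hence, $f$ has no rotation domains, and $\Gamma$ is a Herman curve.
\end{proof}

\end{document}
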